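\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Id}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Dimension-free parallel repetition for tests on unentangled states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the probability that an unentangled state passes many quantum tests at once. Products of conjugate random channels show that this probability is not multiplicative, and it has been an open problem whether it decays exponentially at a rate independent of the dimension. We prove that it does. If a test rejects every separable state with probability at least $\delta$, then $n$ copies of the test accept every separable state with probability at most $e^{-\delta n/52}$, for any local dimensions and any number of parties. We also obtain a Hoeffding inequality for repeated tests, and dimension-free lower bounds on the entanglement cost, the regularized relative entropy of entanglement and the regularized minimum output entropy. These results follow from a de Finetti inequality in Bures distance. To prove it, we contract a state with its complex conjugate along generalized Bell states, which multiplies the number of subsystems without increasing the correlation between the parties.
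\end{abstract}

\maketitle

\section{Introduction}

A \emph{test} on a multipartite quantum system is an operator $0\leq M\leq \Id$. The largest probability with which it accepts an unentangled state is
$$h(M)=\max_{\sigma \text{ separable}}\Tr(M\sigma).$$

This number is the soundness error of a proof system with unentangled provers. When $M$ projects onto the range of a Stinespring isometry, it is also the largest output eigenvalue of the corresponding channel. In both settings one needs to understand $h(M^{\otimes n})$, where each party may entangle its own $n$ subsystems. Such entanglement helps: Hayden and Winter \cite{hw} found tests with $h(M\otimes\bar M)\approx h(M)$, by feeding Bell states to a channel and its complex conjugate. The same pairing underlies Hastings' counterexample \cite{has}. Collins, Fukuda and Nechita \cite{cfn} analysed it in detail for random unitary channels and generalized Bell inputs.

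Two tests can thus be passed for the price of one. We are concerned with whether arbitrarily many can. The \emph{weak multiplicativity} problem, which goes back to Harrow and Montanaro \cite{hm,mon}, asks in the form studied by Lancien and Winter \cite{lw} whether
\begin{equation}\label{eq:problem}
h(M)\leq 1-\delta\quad\Longrightarrow\quad h(M^{\otimes n})\leq e^{-f(\delta)n}
\end{equation}
for a function $f>0$ that does not depend on the dimensions. The answer is yes. Here is a summary of our results; the full statements are Theorems \ref{thm:definetti}, \ref{thm:product} and \ref{thm:threshold}.

\begin{theorem}
Let any number of parties share $n$ sites of arbitrary finite dimensions.

In any state, the squared Bures distances from the $n$ single-site marginals to the separable states add up to at most $20$ times the total correlation between the parties.

For any tests $M_1,\ldots,M_n$ on the sites,
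$$h(M_1\otimes\cdots\otimes M_n)\leq\exp\Big(-\frac1{52}\sum_{i=1}^n\big(1-h(M_i)\big)\Big).$$
Moreover, a separable state passes at least $\sum_i h(M_i)+\epsilon n$ of the tests with probability at most $e^{-\epsilon^2n/168}$.
\end{theorem}

Thus \eqref{eq:problem} holds with $f(\delta)=\delta/52$, and the linear dependence on $\delta$ is optimal. To our knowledge, all earlier exponential bounds either depend on the size of the test or apply to special tests. A dimension-dependent rate for projections appears in \cite{avc}, and the rates of \cite{lw} deteriorate with the local dimension or with the Hilbert--Schmidt norm of $M$. Dimension-free rates were known for separable operators $M$ \cite{hm}, for the antisymmetric projection \cite{csw}, and for random subspaces \cite{mon,fn}. Recent work has widened the known violations of additivity \cite{llnw,wang}; our bounds limit such violations from the other side.

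One step of the proof resembles the pairing of \cite{hw,cfn}. We contract the marginals of a state with its complex conjugate, along generalized Bell states whose coefficient matrices are powers of those marginals. This turns $N$ sites into more than $4N$ sites, barely changes a typical site, and does not increase the correlation between the parties. After many rounds the correlation per site is so small that the sites must be almost separable.

The paper is organised as follows. Section \ref{sec:model} fixes the setting. Section \ref{sec:conjugate} develops the contraction with the conjugate state. Section \ref{sec:examples} compares two examples that show what the main theorems can and cannot say. The de Finetti inequality is proved in Section \ref{sec:definetti} and applied to repeated tests in Section \ref{sec:repetition}. Section \ref{sec:conclusions} compares the results with earlier ones and records what remains open.

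\section{Tests on unentangled states}\label{sec:model}

\subsection{The model}
All Hilbert spaces are finite-dimensional, and logarithms are natural. Fix a number $r\geq2$ of parties. A \emph{system} is a space $K=K^1\otimes\cdots\otimes K^r$, whose factor $K^\ell$ belongs to party $\ell$. In a tensor product of systems, party $\ell$ holds all the $\ell$-th factors. The words \emph{product} and \emph{separable} always refer to the division into parties, and $\Sep$ is the convex hull of the product states. When a system is written as $K_1\otimes\cdots\otimes K_n$, we call the $K_i$ its \emph{sites}. We write $\rho_i$ and $\rho_S$ for the marginals on a site $i$ and on a set $S$ of sites.

Let $H(\rho)=-\Tr\rho\log\rho$ and $D(\rho\|\tau)=\Tr\rho(\log\rho-\log\tau)$. If $\rho^\times$ denotes the tensor product of the $r$ marginals held by the parties, the \emph{total correlation} of $\rho$ is
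$$I(\rho)=D(\rho\|\rho^\times)=\min_{\pi\text{ product}}D(\rho\|\pi).$$
For two parties this is the mutual information. It is invariant under complex conjugation. By data processing, it does not increase when each party applies a channel to its own share.

The \emph{Bures distance} is $B(\rho,\sigma)=(2-2\|\sqrt\rho\sqrt\sigma\|_1)^{1/2}$. We use the following standard facts, for which see \cite{wat}. The function $B$ is a metric, and $B(\rho,\sigma)$ is the least distance between purifying unit vectors of $\rho$ and $\sigma$. Its square is jointly convex, and
\begin{equation}\label{eq:fvdg}
B(\rho,\sigma)^2\leq\|\rho-\sigma\|_1\leq 2B(\rho,\sigma).
\end{equation}
Define
$$b(\rho)=\min_{\sigma\in\Sep}B(\rho,\sigma).$$
The function $b^2$ is convex. For every test $M$ and every state $\rho$ we have
\begin{align}
\sqrt{1-h(M)}&\leq\sqrt{1-\Tr(M\rho)}+b(\rho),\label{eq:test-sqrt}\\
\Tr(M\rho)-h(M)&\leq b(\rho).\label{eq:test-linear}
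\end{align}
For \eqref{eq:test-sqrt}, apply the contraction $(\Id-M)^{1/2}$ to optimal purifications of $\rho$ and of a nearest separable state. Inequality \eqref{eq:test-linear} follows from \eqref{eq:fvdg}.

\subsection{Channels and minimum output entropy}
Let $\Phi(X)=\Tr_E(VXV^*)$ be a channel with Stinespring isometry $V$. The projection $VV^*$ is a test for two parties, the output and the environment. The Schmidt decomposition gives
\begin{equation}\label{eq:stinespring}
h(VV^*)=\|\Phi\|_{1\to\infty}:=\max_{\rho}\|\Phi(\rho)\|_\infty .
\end{equation}
Tensor products of channels correspond to tensor products of these tests. We write $H_{\min}^p(\Phi)$ for the minimum output R\'enyi entropy of order $p$, with $p=1$ the von Neumann case. In particular, $H_{\min}^\infty(\Phi)=-\log\|\Phi\|_{1\to\infty}$.

\section{Contracting a state with its complex conjugate}\label{sec:conjugate}

In this section, powers and logarithms of a positive operator are taken on its support and are zero on its kernel. Transposes and complex conjugates refer to fixed product bases. Identity factors are omitted. We use the probability measure
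$$d\mu(t)=\frac{\pi}{2\cosh^2(\pi t)}\,dt,\qquad t\in\R .$$

\subsection{Generalized Bell states and the channels they define}
We begin with one party, who holds a space $K\otimes F$. Let $\varphi=\sum_a e_a\otimes e_a\in F\otimes F$ be the unnormalized Bell vector. It satisfies
\begin{equation}\label{eq:bell}
\varphi^*(Y\otimes X)\varphi=\Tr(YX^T).
\end{equation}
Following \cite{cfn}, we call $\varphi_A=(A\otimes\Id)\varphi$ a generalized Bell vector. Given a state $\rho_{KF}$, we shall take $A=\rho_F^{-z}$ with $\re z=1/2$.

\begin{definition}\label{def:Gamma}
Let $\rho$ be a state on $K\otimes F$, let $P$ be the support projection of $\rho_F$, and put $z=\frac12+it$. For an operator $X$ on $F$, set
$$\Gamma_t^{K|F}(X)=\Tr_F\big[\rho_F^{-\bar z}\,\rho_{KF}\,\rho_F^{-z}\,X^T\big]+\Tr\big[(\Id-P)X^T\big]\,\rho_K .$$
\end{definition}

\begin{lemma}\label{lem:Gamma}
The map $\Gamma_t^{K|F}$ is a quantum channel. If $K=K_1\otimes K_2$, then
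$$\Tr_{K_2}\circ\,\Gamma_t^{K_1K_2|F}=\Gamma_t^{K_1|F}.$$
\end{lemma}

\begin{proof}
By \eqref{eq:bell}, the first term equals $\varphi_A^*(\rho_{KF}\otimes X)\varphi_A$ with $A=\rho_F^{-z}$, so it is completely positive in $X$. Its trace is $\Tr(\rho_F^{1-z-\bar z}X^T)=\Tr(PX^T)$. The second term is completely positive and supplies the missing trace. For fixed $\rho_F$, both terms are linear in $\rho_{KF}$, which gives the last assertion.
\end{proof}

Now let $K$ and $F$ be $r$-party systems and let $\rho$ be a state on $K\otimes F$. We write
$$\Gamma_t^{K|F}=\bigotimes_{\ell=1}^r\Gamma_t^{K^\ell|F^\ell},$$
where the $\ell$-th factor is built from the marginal of $\rho$ on $K^\ell\otimes F^\ell$. This is a product of local channels, and Lemma \ref{lem:Gamma} holds for it too. We shall apply it to the \emph{conjugate} state $\bar\rho_F$, which cancels the transposition in Definition \ref{def:Gamma}.

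\subsection{An estimate for square roots}
The next lemma is a Hilbert--Schmidt form of the recoverability theorem \cite{fr}. Its proof follows the complex interpolation method of Wilde \cite{wil} and of Junge, Renner, Sutter, Wilde and Winter \cite{jrsww}, where the measure $\mu$ also appears, up to scaling. Hilbert--Schmidt estimates with constants depending on the spectra are in \cite{cv}. We need a version without such constants, so we give the proof.

\begin{lemma}\label{lem:sqrt}
Let $\rho,\tau$ be states on $K\otimes F$ with $\supp\rho\subseteq\supp\tau$. For $z=\frac12+it$, put $W_t=\tau^{z}\tau_F^{-z}\rho_F^{z}$. Then $\|W_t\|_2=1$ and
$$\int\big\|\rho^{1/2+it}-W_t\big\|_2^2\,d\mu(t)\leq D(\rho\|\tau)-D(\rho_F\|\tau_F).$$
\end{lemma}

\begin{proof}
Since $\supp\rho_F\subseteq\supp\tau_F$, we have
$$\|W_t\|_2^2=\Tr\big(\tau_F^{-\bar z}\,\tau\,\tau_F^{-z}\rho_F\big)=\Tr\big(\tau_F^{1-z-\bar z}\rho_F\big)=1.$$
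Let $\eta$ be the right-hand side of the asserted inequality, and consider
$$g(w)=\Tr\big(\rho^{1-w}\tau^{w}\tau_F^{-w}\rho_F^{w}\big),\qquad w\in\C .$$
This is a finite linear combination of functions $e^{cw}$ with $c$ real. It is therefore entire, and bounded on the strip $0\leq\re w\leq1/2$. The support projections of $\tau$, $\tau_F$ and $\rho_F$ all act as the identity on $\supp\rho$. Hence
$$g(0)=1,\qquad g'(0)=\Tr\rho\,(-\log\rho+\log\tau-\log\tau_F+\log\rho_F)=-\eta .$$

Put $u=1-\re g$. On the left boundary, $g(it)$ is the expectation of a contraction in the state $\rho$, so $u(it)\geq0$. On the right boundary, $g(\frac12+it)$ is the inner product of the Hilbert--Schmidt unit vectors $\rho^{1/2+it}$ and $W_t$, so
$$u(\tfrac12+it)=\tfrac12\big\|\rho^{1/2+it}-W_t\big\|_2^2 .$$
Apply the Poisson formula for the strip to the bounded harmonic function $u$, and discard the nonnegative contribution of the left boundary. For $0<x<1/2$ this gives
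$$u(x)\geq\int\frac{\sin(2\pi x)}{\cosh(2\pi t)+\cos(2\pi x)}\;u(\tfrac12+it)\,dt .$$
Divide by $x$ and let $x\downarrow0$. The left side tends to $\eta$, and the kernel tends to $\pi/\cosh^2(\pi t)$. Fatou's lemma yields $\eta\geq\int 2u(\frac12+it)\,d\mu(t)$, as required.
\end{proof}

\subsection{Rebuilding a marginal from the conjugate state}
The operator $W_tW_t^*$ is the output of the rotated Petz recovery map used in \cite{wil,jrsww}. We use the product in the opposite order, $W_t^*W_t$.

\begin{theorem}\label{thm:rebuild}
Let $K,F$ be $r$-party systems and let $\rho$ be a state on $K\otimes F$. Then
$$\int B\Big(\rho_K,\ \Gamma_t^{K|F}(\bar\rho_F)\Big)^2d\mu(t)\leq I(\rho_{KF})-I(\rho_F).$$
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:sqrt} with $\tau=\rho^\times$. Then $\tau_F=(\rho_F)^\times$, and the bound in that lemma is $I(\rho_{KF})-I(\rho_F)$. Operators acting only on $F$ can be moved cyclically under $\Tr_F$, so
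$$\Tr_F(W_t^*W_t)=\Tr_F\big[\rho_F^{\bar z}\tau_F^{-\bar z}\,\tau\,\tau_F^{-z}\rho_F^{z}\big]=\Tr_F\big[\tau_F^{-\bar z}\,\tau\,\tau_F^{-z}\,\rho_F\big].$$
The operator $\tau_F^{-\bar z}\tau\tau_F^{-z}$ is the tensor product, over the parties, of the operators appearing in Definition \ref{def:Gamma}. Also, $(\bar\rho_F)^T=\rho_F$ is supported in $\supp\tau_F$, so the second terms in that definition contribute nothing. Therefore
$$\Tr_F(W_t^*W_t)=\Gamma_t^{K|F}(\bar\rho_F).$$
On the other hand, $\Tr_F[(\rho^z)^*\rho^z]=\rho_K$. The unit vectors $W_t^*$ and $(\rho^z)^*$ of the Hilbert--Schmidt space thus purify the two states in the statement. Their Bures distance is at most $\|\rho^z-W_t\|_2$, and the result follows.
\end{proof}

The advantage over the Petz map is the consistency property in Lemma \ref{lem:Gamma}. When $K$ consists of many sites, one application of $\Gamma_t^{K|F}$ produces all of them, and the marginal at site $i$ is exactly the output of $\Gamma_t^{K_i|F}$. The error at that site is then governed by $I(\rho_{K_iF})-I(\rho_F)$ alone, however many other sites are produced.

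\section{Conjugate pairs versus antisymmetric states}\label{sec:examples}

We look at two known examples with two parties. They are not needed for the proofs.

The first is the conjugate pair of \cite{hw}. Let $\Pi$ be a projection on $\C^d\otimes\C^d$, and consider the test $\Pi\otimes\bar\Pi$. If each party prepares a normalized Bell state on its two subsystems, then \eqref{eq:bell} shows that
$$h(\Pi\otimes\bar\Pi)\geq d^{-2}\Tr\Pi .$$
Take $\Pi$ Haar-random of rank $\lfloor(1-\delta)d^2\rfloor$. For a fixed unit vector, the acceptance probability deviates from its mean by $\epsilon$ with probability at most $2e^{-c\epsilon^2d^2}$. The unit product vectors have an $\epsilon$-net of size $(C/\epsilon)^{4d}$. Hence $h(\Pi)\to1-\delta$ in probability as $d\to\infty$. Letting $\delta\to0$, we see that the constant $1/52$ in our main theorem cannot be replaced by any number larger than $1/2$.

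The second example is the antisymmetric unit vector in $(\C^d)^{\otimes d}$, studied in \cite{csw}. Give the factors $A_1,\ldots,A_{d-1}$ to one party and the last factor $B$ to the other. The mutual information between the parties is $2\log d$. Each marginal $\rho_{A_iB}$ is supported on the antisymmetric subspace, whose projection has $h=1/2$. By \eqref{eq:test-sqrt},
$$\sum_{i=1}^{d-1}b(\rho_{A_iB})^2\geq\frac{d-1}{2}.$$
So no bound on this sum in terms of the mutual information alone can be linear, or even polynomial. This is the obstacle for arguments that split only one of the parties, such as those based on extendibility. In the next section, every party is split into sites.

\section{States with little correlation per site}\label{sec:definetti}

\begin{theorem}\label{thm:definetti}
For every state $\rho$ on $n$ sites shared by $r$ parties,
$$\sum_{i=1}^n b(\rho_i)^2\leq20\,I(\rho).$$
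\end{theorem}

No symmetry is assumed, and the sites may be arbitrarily entangled with one another within each party. We give two consequences before the proof. Both concern two parties.

Recall that the entanglement of formation $E_F(\rho)$ is the least average entanglement entropy in a decomposition of $\rho$ into pure states. The entanglement cost is $E_C(\rho)=\lim_n E_F(\rho^{\otimes n})/n$ \cite{hht}. The mutual information of a pure state is twice its entanglement entropy, and $b^2$ is convex. This gives the first consequence.

\begin{corollary}\label{cor:cost}
Every state $\rho$ on $A_1B_1\cdots A_nB_n$ satisfies
$$E_F(\rho)\geq\frac1{40}\sum_{i=1}^n b(\rho_{A_iB_i})^2 .$$
In particular, every bipartite state $\rho$ satisfies
$$E_C(\rho)\geq\frac{b(\rho)^2}{40}\geq\frac1{160}\min_{\sigma\in\Sep}\|\rho-\sigma\|_1^2 .$$
\end{corollary}

Next, let $\Phi_i$ be channels with Stinespring isometries $V_i$, and apply the theorem to a unit vector in the range of $V_1\otimes\cdots\otimes V_n$. Its $i$-th marginal passes the test $V_iV_i^*$ with certainty. Equations \eqref{eq:test-sqrt} and \eqref{eq:stinespring} then give the second consequence.

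\begin{corollary}\label{cor:moe}
For all quantum channels $\Phi_1,\ldots,\Phi_n$,
$$H^1_{\min}(\Phi_1\otimes\cdots\otimes\Phi_n)\geq\frac1{40}\sum_{i=1}^n\big(1-\|\Phi_i\|_{1\to\infty}\big).$$
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm:definetti}]
Fix the systems $K_1,\ldots,K_n$ that form the sites of $\rho$. An \emph{array} is a state $\omega$ on any number $N\geq1$ of sites, each of which is a copy of one of $K_1,\ldots,K_n$. Define
$$R(\omega)=\Big(\frac1N\sum_{i=1}^Nb(\omega_i)^2\Big)^{1/2},\qquad
R_*(x)=\sup\big\{R(\omega):\ \omega\text{ an array with }I(\omega)\leq xN\big\}.$$
Note that $R_*\leq\sqrt2$. It suffices to prove $R_*(x)\leq2\sqrt{5x}$ for all $x\geq0$. We first compare $R_*(x)$ with $R_*(x/4)$, and then iterate.

\medskip
{\bf Step 1:} We show that
\begin{equation}\label{eq:recursion}
R_*(x)\leq\sqrt{5x}+R_*(x/4).
\end{equation}
Let $\omega$ be an array on $N$ sites with $I(\omega)\leq xN$. Let $I_k$ be the average of $I(\omega_S)$ over all sets $S$ of $k$ sites. Then $0=I_0\leq I_1\leq\cdots\leq I_N=I(\omega)$. Considering the first $\lceil N/5\rceil$ increments, we find an integer $k\geq0$ with
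\begin{equation}\label{eq:choice}
5k<N,\qquad I_{k+1}-I_k\leq5x .
\end{equation}

Choose five disjoint sets $S_1,\ldots,S_5$ of $k$ sites uniformly at random. Independently, choose $t$ with law $\mu$. For $j=1,\ldots,5$, let $\Gamma_j$ be the channel $\Gamma_t^{K|F}$ built from $\omega$, where $F$ consists of the sites in $S_j$ and $K$ consists of \emph{all} the sites outside $S_j$. If $k=0$, then $F$ is one-dimensional. The five channels have disjoint inputs, so we can form
$$\omega'=(\Gamma_1\otimes\cdots\otimes\Gamma_5)\big(\bar\omega_{S_1\cup\cdots\cup S_5}\big).$$
This is an array. Its sites are labelled by the pairs $(i,j)$ with $i\notin S_j$, and the site $(i,j)$ is a copy of site $i$. Their number is
$$N'=5(N-k)>4N .$$
The state $\omega'$ is obtained from $\bar\omega$ by local channels. Hence $I(\omega')\leq I(\omega)\leq (x/4)N'$, and so
\begin{equation}\label{eq:diluted}
R(\omega')\leq R_*(x/4)
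\end{equation}
for every choice of the sets and of $t$.

The channels preserve traces, so Lemma \ref{lem:Gamma} identifies the marginals of $\omega'$:
$$\omega'_{(i,j)}=\Gamma_t^{\,i|S_j}(\bar\omega_{S_j}).$$
Now choose a label $(i,j)$ uniformly at random. Then $S_j$ is a uniform set of $k$ sites, and $i$ is uniform outside it. In particular, $i$ is uniform among the $N$ sites, and $S_j\cup\{i\}$ is a uniform set of $k+1$ sites. Theorem \ref{thm:rebuild} and \eqref{eq:choice} give
\begin{equation}\label{eq:close}
\E\,B\big(\omega_i,\omega'_{(i,j)}\big)^2\leq\E\big[I(\omega_{S_j\cup\{i\}})-I(\omega_{S_j})\big]=I_{k+1}-I_k\leq5x .
\end{equation}
By the triangle inequality, $b(\omega_i)\leq B(\omega_i,\omega'_{(i,j)})+b(\omega'_{(i,j)})$. Minkowski's inequality, together with \eqref{eq:diluted} and \eqref{eq:close}, now yields
$$R(\omega)=\big(\E\,b(\omega_i)^2\big)^{1/2}\leq\sqrt{5x}+\big(\E\,R(\omega')^2\big)^{1/2}\leq\sqrt{5x}+R_*(x/4).$$
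This proves \eqref{eq:recursion}.

\medskip
{\bf Step 2:} Applying \eqref{eq:recursion} $m$ times gives
$$R_*(x)\leq\sqrt{5x}\sum_{j=0}^{m-1}2^{-j}+R_*(4^{-m}x)\leq2\sqrt{5x}+R_*(4^{-m}x).$$
The list $K_1,\ldots,K_n$ stays the same throughout. By Lemma \ref{lem:finite} below, the last term tends to zero as $m\to\infty$. This completes the proof.
\end{proof}

It remains to prove the lemma just used. It is a standard chain-rule argument, of the kind found in \cite{bh}. Its constant depends on the dimensions, but this constant disappears in the limit taken in Step 2.

\begin{lemma}\label{lem:finite}
There is a constant $\kappa$, depending only on $K_1,\ldots,K_n$, such that $R_*(x)^2\leq\kappa\sqrt{2x}$.
\end{lemma}

\begin{proof}
For each system in the list, fix an informationally complete measurement for each party. Their tensor product $\mathcal M$ is an injective linear map. The list is finite, so there is a constant $\kappa$ with $\|X\|_1\leq\kappa\|\mathcal M(X)\|_1$ for every Hermitian operator $X$ on any of these systems.

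Let $\omega$ be an array with $I(\omega)\leq xN$, and measure all its sites. Let $Y_i=(Y_i^1,\ldots,Y_i^r)$ be the outcomes at site $i$. Let $p$ be the joint law of all outcomes, and let $p^\times$ be the product of its $r$ marginals. By data processing and the classical chain rule,
$$I(\omega)\geq D(p\|p^\times)=\sum_{i=1}^N\E\,D\Big(p_{Y_i|Y_{<i}}\,\Big\|\,\bigotimes_{\ell}p_{Y_i^\ell|Y^\ell_{<i}}\Big)\geq\sum_{i=1}^N\E\,I\big(p_{Y_i|Y_{<i}}\big).$$
Let $\theta_i$ be the state of site $i$ conditioned on $Y_{<i}$, before that site is measured. Then $\E\,\theta_i=\omega_i$, and $\sigma_i=\E\,\theta_i^\times$ is separable. Moreover, $\mathcal M(\theta_i)=p_{Y_i|Y_{<i}}$, and $\mathcal M(\theta_i^\times)$ is the product of the marginals of this law. By \eqref{eq:fvdg} and Pinsker's inequality,
$$b(\omega_i)^2\leq\|\omega_i-\sigma_i\|_1\leq\E\|\theta_i-\theta_i^\times\|_1\leq\kappa\,\E\sqrt{2I\big(p_{Y_i|Y_{<i}}\big)}.$$
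Average over $i$ and use the concavity of the square root.
\end{proof}

\section{Products of tests}\label{sec:repetition}

In this section, $M_1,\ldots,M_n$ are tests on $n$ sites shared by $r$ parties. We condition on the outcomes of some of the tests and examine the remaining sites. This strategy comes from classical parallel repetition \cite{raz}, and Lancien and Winter \cite{lw} applied it to the present problem. The conditioning creates little correlation, and Theorem \ref{thm:definetti} converts this into a bound that is free of dimensions.

\subsection{Passing all the tests}

\begin{theorem}\label{thm:product}
For all tests $M_1,\ldots,M_n$,
$$h(M_1\otimes\cdots\otimes M_n)\leq\exp\Big(-\frac1{52}\sum_{i=1}^n\big(1-h(M_i)\big)\Big).$$
\end{theorem}

For $h\in[1/2,1]$ we have $1-h\geq\log(1/h)/(2\log2)$. In this range, the theorem therefore gives multiplicativity up to a universal exponent.

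\begin{corollary}\label{cor:exponent}
If $h(M)\geq1/2$, then $h(M)^n\leq h(M^{\otimes n})\leq h(M)^{n/73}$ for all $n$.
\end{corollary}

For $p>1$, R\'enyi entropies satisfy $H^\infty\leq H^p\leq\frac p{p-1}H^\infty$. With \eqref{eq:stinespring}, this bounds the regularized minimum output entropy in terms of its single-copy value.

\begin{corollary}\label{cor:renyi}
For every channel $\Phi$, every $p\in(1,\infty]$ and every $n$,
$$\frac1nH^p_{\min}(\Phi^{\otimes n})\geq\frac1{52}\Big(1-e^{-(1-1/p)H^p_{\min}(\Phi)}\Big).$$
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Put $Q_i=\Id-M_i$ and $\Delta=\sum_i(1-h(M_i))$. Let $\sigma$ be a product state that passes all the tests with probability $e^{-\lambda}>0$. We must show that $\Delta\leq52\lambda$.

For a set $T$ of sites, put $M_T=\bigotimes_{i\in T}M_i$ and
$$p_T=\Tr(M_T\sigma)\geq e^{-\lambda},\qquad\omega^T=p_T^{-1}\Tr_T(M_T\sigma).$$
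Thus $\omega^T$ is the state of the sites outside $T$, given that the tests in $T$ have accepted. Since $M_T\leq\Id$, we have $\omega^T\leq e^\lambda\sigma_{T^c}$, and $\sigma_{T^c}$ is a product state. Operator monotonicity of the logarithm gives $I(\omega^T)\leq D(\omega^T\|\sigma_{T^c})\leq\lambda$. By Theorem \ref{thm:definetti},
\begin{equation}\label{eq:sum-b}
\sum_{i\notin T}b(\omega_i^T)^2\leq20\lambda\qquad\text{for every }T .
\end{equation}

For $s\in[0,1]$, define
$$Z(s)=\Tr\Big[\sigma\bigotimes_{i=1}^n(\Id-sQ_i)\Big]=\sum_Ts^{|T|}(1-s)^{n-|T|}\,p_T .$$
We have $Z(0)=1$ and $Z(s)\geq e^{-\lambda}$. By the mean value theorem, there is an $s\in(0,1/4)$ with $-Z'(s)/Z(s)\leq4\lambda$. Fix this $s$, and choose $T$ with probability $s^{|T|}(1-s)^{n-|T|}p_T/Z(s)$. Summing over the sets that avoid $i$ gives
$$\P(i\notin T)=\frac{1-s}{Z(s)}\Tr\Big[\sigma\bigotimes_{j\neq i}(\Id-sQ_j)\Big]\geq1-s .$$
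In the same way,
$$\E\sum_{i\notin T}\Tr(Q_i\omega_i^T)=\frac{1-s}{Z(s)}\sum_{i=1}^n\Tr\Big[\sigma\Big(Q_i\otimes\bigotimes_{j\neq i}(\Id-sQ_j)\Big)\Big]=-(1-s)\frac{Z'(s)}{Z(s)}\leq4(1-s)\lambda .$$

Apply \eqref{eq:test-sqrt} to $M_i$ and $\omega_i^T$, and take the $L^2$ norm over the pairs $(T,i)$ with $i\notin T$. Minkowski's inequality, \eqref{eq:sum-b} and the last two displays yield
$$\sqrt{(1-s)\Delta}\leq\sqrt{4(1-s)\lambda}+\sqrt{20\lambda}.$$
As $1-s\geq3/4$, we obtain $\Delta\leq(2+\sqrt{80/3})^2\lambda\leq52\lambda$.
\end{proof}

\subsection{Passing a fraction of the tests}

\begin{theorem}\label{thm:threshold}
Measure $\{M_i,\Id-M_i\}$ at each site $i$ of a separable state, and let $X$ be the number of tests that accept. For every $\epsilon>0$,
$$\P\Big(X\geq\sum_{i=1}^nh(M_i)+\epsilon n\Big)\leq e^{-\epsilon^2n/168}.$$
\end{theorem}

The first consequence concerns proof systems. Its completeness bound is the classical Hoeffding inequality, applied to independent honest proofs.

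\begin{corollary}\label{cor:qma}
Consider a verifier with $r$ unentangled provers, completeness $c$ and soundness $s<c$. Run it $n$ times in parallel with the same $r$ provers, and accept if at least $(c+s)n/2$ runs accept. The resulting verifier has completeness at least $1-e^{-(c-s)^2n/2}$ and soundness at most $e^{-(c-s)^2n/672}$.
\end{corollary}

The second concerns the regularized relative entropy of entanglement,
$$E_R^\infty(\rho)=\lim_{n\to\infty}\frac1n\min_{\sigma\in\Sep}D(\rho^{\otimes n}\|\sigma).$$

\begin{corollary}\label{cor:ree}
Every state $\rho$ satisfies $E_R^\infty(\rho)\geq\frac1{672}\min_{\sigma\in\Sep}\|\rho-\sigma\|_1^2$.
\end{corollary}

\begin{proof}
Let $\epsilon=\frac12\min_{\sigma\in\Sep}\|\rho-\sigma\|_1$, and suppose that $\epsilon>0$. By the minimax theorem, some test $M$ satisfies $\Tr(M\rho)=h(M)+\epsilon$. Fix $0<\epsilon'<\epsilon$ and apply $M$ at each of $n$ sites. The event $X\geq(h(M)+\epsilon')n$ has probability $1-o(1)$ in the state $\rho^{\otimes n}$. It has probability at most $e^{-\epsilon'^2n/168}$ in every separable state $\sigma$. Data processing gives
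$$D(\rho^{\otimes n}\|\sigma)\geq(1-o(1))\,\epsilon'^2n/168-\log2,$$
uniformly in $\sigma$. Let $n\to\infty$, and then $\epsilon'\uparrow\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
By linearity we may assume that the state is a product state $\sigma$. Let $o_i\in\{0,1\}$ indicate acceptance at site $i$, and put $f_i=o_i-h(M_i)\in[-1,1]$. Let $T$ be a uniformly random subset of the sites, independent of the outcomes $o$, and denote the law of $(T,o)$ by $\P_0$. For $\lambda>0$, define
$$\psi(\lambda)=\log\E_0\,e^{\lambda\sum_{i\in T}f_i},\qquad d\P_\lambda=e^{\lambda\sum_{i\in T}f_i-\psi(\lambda)}\,d\P_0 .$$
Then
$$\psi'(\lambda)=\E_\lambda\sum_{i\in T}f_i,\qquad D(\P_\lambda\|\P_0)=\lambda\psi'(\lambda)-\psi(\lambda).$$
We bound $\E_\lambda\sum_{i\notin T}f_i$ from both sides.

Under $\P_\lambda$ and given $o$, site $i$ belongs to $T$ with probability $e^{\lambda f_i}/(1+e^{\lambda f_i})$. Hence
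\begin{equation}\label{eq:lower}
\E_\lambda\sum_{i\notin T}f_i=\psi'(\lambda)-\E_\lambda\sum_{i=1}^nf_i\tanh(\lambda f_i/2)\geq\psi'(\lambda)-\frac{\lambda n}2 .
\end{equation}

For the upper bound, fix $T$. Let $\sigma^{o_T}$ be the state of the sites outside $T$, given the outcomes $o_T$ inside $T$. Put
$$\omega^T=\sum_{o_T}\P_\lambda(o_T\,|\,T)\,\sigma^{o_T}.$$
The density of $\P_\lambda$ depends only on $(T,o_T)$. So, for $i\notin T$, we have $\E_\lambda[f_i\,|\,T]=\Tr(M_i\omega_i^T)-h(M_i)$. The product state $\sigma_{T^c}$ is the mixture of the same states $\sigma^{o_T}$ with weights $\P_0(o_T\,|\,T)$. By data processing and the chain rule,
$$\E_\lambda I(\omega^T)\leq\E_\lambda D(\omega^T\|\sigma_{T^c})\leq D(\P_\lambda\|\P_0).$$
Using \eqref{eq:test-linear}, the Cauchy--Schwarz inequality and Theorem \ref{thm:definetti}, we get
\begin{equation}\label{eq:upper}
\E_\lambda\sum_{i\notin T}f_i\leq\E_\lambda\sum_{i\notin T}b(\omega_i^T)\leq\sqrt{20n\big(\lambda\psi'(\lambda)-\psi(\lambda)\big)} .
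\end{equation}

Suppose that $\psi(\lambda)\geq0$. By \eqref{eq:lower} and \eqref{eq:upper}, the number $v=\psi'(\lambda)/(n\lambda)$ is nonnegative and satisfies $v-\frac12\leq\sqrt{20v}$. This forces $v\leq21$. Thus $\psi'(\lambda)\leq21n\lambda$ wherever $\psi(\lambda)\geq0$. If $\psi(\lambda)>0$, we integrate this bound from the last zero of $\psi$ in $[0,\lambda]$, which exists because $\psi(0)=0$. It follows that
$$\psi(\lambda)\leq\tfrac{21}2\,n\lambda^2\qquad\text{for all }\lambda>0 .$$
Finally, averaging over $T$ and using $(1+e^y)/2\geq e^{y/2}$ gives $e^{\psi(\lambda)}\geq\E_0\,e^{\frac\lambda2\sum_if_i}$. By Markov's inequality,
$$\P\Big(\sum_{i=1}^nf_i\geq\epsilon n\Big)\leq\exp\Big(-\frac{\lambda\epsilon n}2+\frac{21}2n\lambda^2\Big).$$
The choice $\lambda=\epsilon/42$ completes the proof.
\end{proof}

\section{Conclusions and final remarks}\label{sec:conclusions}

We close by setting our bounds beside the earlier ones.

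For proof systems, Harrow and Montanaro \cite{hm} reduce the error by first modifying the verifier, using the product test, so that its accepting operator becomes separable. Corollary \ref{cor:qma} shows that plain repetition already works for every verifier. The number of repetitions does not depend on the length of the proofs or on the number of provers.

For entanglement measures, it was known that $E_C$ and $E_R^\infty$ are positive on entangled states \cite{yhhs,pia}. The quantitative bounds of \cite{pia,bcy} involve norms defined by restricted measurements, and they lose a dimension factor when converted to the trace norm. Corollaries \ref{cor:cost} and \ref{cor:ree} have no such factor. By contrast, the antisymmetric state has squashed entanglement $O(1/d)$ while staying at constant distance from the separable states \cite{csw}, so no such bound can hold for squashed entanglement.

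Our results do not settle two stronger statements. The first is the bound $h(M^{\otimes n})\leq h(M)^{\alpha n}$ with a universal $\alpha>0$ for \emph{all} tests, as considered in \cite{mon}. Theorem \ref{thm:product} gives it when $h(M)$ is bounded away from zero, but its rate does not improve as $h(M)\to0$. The second is the weak additivity conjecture of Aaronson, Beigi, Drucker, Fefferman and Shor \cite{abdfs}. Applying Corollary \ref{cor:cost} to the $n$ cyclic matchings of the subsystems and averaging gives
$$E_F(\rho)\geq\frac1{40n}\sum_{i,j=1}^nb(\rho_{A_iB_j})^2 .$$
Up to the constant, the conjecture is this inequality with $E_F(\rho_{A_iB_j})$ in place of $b(\rho_{A_iB_j})^2$. In both cases the missing ingredient is an analogue of the recursion \eqref{eq:recursion} for a measure of entanglement that, unlike $b$, is unbounded.

\end{document}
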